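\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,enumitem,cite,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\tP}{\widetilde{\mathcal P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\vol}{vol}

\title{A Dichotomy for Solving Nonlinear Laplacian Systems\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

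\begin{document}
\maketitle

\begin{abstract}
A nonlinear Laplacian system asks for vertex potentials that minimize a weighted sum of local convex energies minus a linear demand term, where each energy depends only on differences of potentials.
We prove a dichotomy for the systems built from graph edges and an arbitrary finite set $\Gamma$ of semialgebraic energies.
If every energy in $\Gamma$ satisfies an approximate Markov property, then systems with $m$ terms can be solved to high accuracy in deterministic $m^{1+o(1)}$ time.
Otherwise, general sparse linear systems reduce to them in nearly-linear time.
The criterion is decidable, and it requires neither smoothness nor submodularity.
The algorithm smooths each energy so that its Hessian norm is comparable to the total variation of a small graph.
The reduction extracts a weighted-average constraint from any energy that violates the criterion.
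As an application, we classify submodular Laplacians of bounded rank: weighted arcs and directed cut hyperedges admit almost-linear-time solvers, and every other splitting function is as hard as sparse linear programming.
\end{abstract}

\tableofcontents

\section{Introduction}

Fast solvers for graph Laplacians \cite{ST} have been extended one model at a time: to elliptic finite elements \cite{BHV}, to flows with convex costs \cite{CKL}, and recently to the cut-based hypergraph Laplacian \cite{Y26}. Other models that look equally close to graphs, such as two-commodity Laplacians and trusses, are as hard as arbitrary linear systems \cite{KZ}. One would like a rule that predicts, from the local interaction alone, which of these two outcomes occurs.

The question is already interesting for submodular Laplacians \cite{Y19}, which let a hyperedge charge different amounts for different ways of being split. Fujii, Soma, and Yoshida solve these systems in polynomial time \cite{FSY}. Yoshida's almost-linear-time algorithm \cite{Y26} treats the all-or-nothing splitting function, and it relies on a feature of that function: the dual cost of a hyperedge depends on a single scalar. This leaves open whether the restriction comes from the method or from the problem. We give a rule that covers all semialgebraic convex interactions between potential differences, and it answers this question in particular.

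\subsection{Problem setting}

A \emph{local energy} of arity $k\ge2$ is a convex function $f:\R^k\to\R$ with $f(y+t\1)=f(y)$ for all $y$ and $t$. A \emph{network} has a vertex set $V$, a demand $s\in\R^V$ with $\ip{s}{\1}=0$, and $m$ terms. A term $e$ consists of a tuple of distinct vertices, a weight $w_e>0$, and a local energy $f_e$. Every vertex occurs in some term. Writing $x_e$ for the restriction of $x\in\R^V$ to the tuple, the objective is
\[
\cP(x):=\sum_e w_ef_e(x_e)-\ip{s}{x}.
\]
Its minimizers are the solutions of the Laplacian system $s\in\partial\bigl(\sum_ew_ef_e\bigr)(x)$.

Let $\Gamma$ be a finite set of local energies. In a \emph{$\Gamma$-network}, each $f_e$ is a member of $\Gamma$ or the ordinary edge energy $(y_1-y_2)^2$. We call an energy \emph{semialgebraic} if its graph is described by a Boolean combination of polynomial inequalities with integer coefficients. Piecewise polynomials with rational data and rational powers of $\ell_r$-norms with rational $r$ are examples.

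\begin{definition}[Input model and accuracy]\label{def:model}
The input includes a power of two $U\ge m$ with $\log U=\log^{O(1)}m$. Weights and demands are integer multiples of $1/U$ of magnitude at most $U$. A \emph{$U$-solution} is a point $x\in\R^V$ with
\[
\cP(x)\le\min_{\norm{y}_\infty\le U}\cP(y)+1/U .
\]
\end{definition}

Thus, if some minimizer is quasipolynomially bounded, one may request additive error $\exp(-\log^Cm)$ for any constant $C$, as in \cite{Y26}.

Our criterion is expressed through the second difference
\[
\Delta_f(x;u):=f(x+u)+f(x-u)-2f(x).
\]
Let $u_+$ denote the coordinatewise positive part of $u$.

\begin{definition}[Quasi-Markov energies]\label{def:markov}
For $\kappa\ge1$, a local energy $f$ is \emph{$\kappa$-Markov} if
\[
\Delta_f(x;u_+/\kappa)\le\Delta_f(x;u)\qquad(\forall x,u\in\R^k).
\]
It is \emph{quasi-Markov} if this holds for some $\kappa$.
\end{definition}

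For a quadratic form and $\kappa=1$, this is the Markov property of Beurling and Deny \cite{BD}, which singles out graph Laplacians. In general, it says that truncating a perturbation cannot make it much more expensive, at any base point and at any scale.

\subsection{Our results}

\begin{theorem}[Informal main theorem]\label{thm:intro}
Let $\Gamma$ be a finite set of semialgebraic local energies.
\begin{enumerate}[label=(\roman*)]
\item If every member of $\Gamma$ is quasi-Markov, then $U$-solutions of $\Gamma$-networks can be computed deterministically in $m^{1+o(1)}$ time.
\item Otherwise, solving an arbitrary linear system with $n$ nonzero entries and polynomially bounded data, solution, and inverse accuracy reduces in nearly-linear time to solving one $\Gamma$-network with $O(n\log n)$ terms.
\end{enumerate}
It is decidable which case holds. The formal statement is Theorem~\ref{thm:dichotomy}.
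\end{theorem}

Part (i) holds more generally for quasi-Markov energies of bounded arity given by evaluation oracles (Theorem~\ref{thm:solver}). It covers all submodular local energies, and also non-submodular ones such as $\ell_r$-norm hyperedges and nonlinear finite elements on obtuse meshes. For comparison, the recent general algorithm of Jiang, Li, Sidford, and Zhang for sums of convex terms of constant rank takes more than quadratic time on sparse instances \cite{JLSZ}.

Part (ii) is a reduction, not an unconditional lower bound. General sparse linear systems can be solved in nearly quadratic time \cite{Kel}, and no almost-linear-time algorithm is known. Unless such an algorithm exists, Definition~\ref{def:markov} is exactly the condition for almost-linear-time solvability. In many cases the reduction starts from linear programming, and this gives a complete answer for submodular Laplacians.

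\begin{theorem}[Informal submodular Laplacian theorem]\label{thm:intro-sub}
Let $F:2^{[k]}\to\mathbb Q_{\ge0}$ be submodular with $F(\emptyset)=F([k])=0$, let $\hat F$ be its Lov\'asz extension, and let $\Gamma=\{\hat F^2\}$. If $F$ depends on at most two elements, or is a multiple of the cut function of a directed hyperedge, then $\Gamma$-networks can be solved in almost-linear time. For every other $F$, they are as hard as sparse linear programming. The formal statement is Theorem~\ref{thm:submodular}.
\end{theorem}

For example, consider four-vertex hyperedges that charge $1$ for a $1$--$3$ split and $c\in[1,2]$ for a $2$--$2$ split. Minimum cuts reduce to graph cuts for all these $c$ \cite{VBK}. The Laplacian system is easy for $c=1$ and hard for every rational $c>1$. Hardness occurs already in arity three, for $(|y_1-y_2|+|y_1-y_3|)^2$.

\subsection{Technical overview}

Both halves of the proof study one object: the set $A_x$ of approximate subgradients of a scaled energy at a point $x$. The width of $A_x$ in direction $u$ is a seminorm $N_x(u)$.

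\paragraph{Step 1: the criterion describes the shape of $A_x$.}
The unit ball of $N_x$ is comparable to a sublevel set of $\Delta(x;\cdot)$. So the quasi-Markov property says that truncation is bounded in $N_x$, uniformly in $x$ and in the scale. Any such seminorm is comparable to the total variation $\sum c_{ij}|u_i-u_j|$ of a weighted graph.

\paragraph{Step 2: smoothing turns this shape into a Hessian.}
We replace the maximum in $h=h^{**}$ by a logarithm of an integral. The result is self-concordant, is close to $h$, and has a Hessian norm comparable to $N_x$. Each term thus behaves locally like a small graph, although this graph changes with $x$.

\paragraph{Step 3: descent along cuts.}
Far from the minimum, some cut in the union of these graphs is a good descent direction. The data structure of van den Brand et al.\ \cite{BCK} finds and applies such cuts in subpolynomial amortized time. A term's graph is rebuilt only after its potentials have moved appreciably in the local norm.

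\paragraph{Step 4: failure of the criterion produces a lever.}
If truncation is unbounded, an ellipsoid approximating $A_x$ defines a nearly flat simplex. We show that contracting edges of this simplex exposes a triangle with an angle close to $\pi$. The triangle gives a \emph{lever}: a gadget that enforces $y_b=(1-\theta)y_a+\theta y_c$ at negligible cost. We have no control over $\theta$.

\paragraph{Step 5: three levers add.}
Three levers can be combined so that $\theta$ cancels and an addition constraint remains. Semialgebraicity makes all gadget parameters polynomial in the accuracy. Additions then express any linear system.

\subsection{Related work}

\paragraph{Flow algorithms.}
Chen et al.\ \cite{CKL} introduced the $\ell_1$ interior-point framework and applied it to separable convex flows; Yoshida \cite{Y26} reduces hypergraph Laplacians to that setting. The descent in Step~3 follows the dual, cut-based version of the framework \cite{BCK}, and we use its data structure as a black box. Wice recently obtained randomized nearly-linear time for min-cost flow \cite{Wice}. Our aim is to identify the class of problems, and we do not optimize the $m^{o(1)}$ factor. For arbitrary convex terms in two variables, not necessarily functions of a difference, the algorithm of \cite{JLSZ} takes $\widetilde O(|V|\sqrt m+m)$ time. Energies without translation invariance are outside our classification.

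\paragraph{Approximating local terms by graphs.}
Boman, Hendrickson, and Vavasis precondition quadratic finite elements by Laplacians \cite{BHV}. Axiotis et al.\ minimize decomposable submodular set functions by repeatedly approximating each term by a directed graph \cite{AKM}. Lemma~\ref{lem:graph} is an approximate version of the union-of-intersections argument behind such approximations \cite{DDS}. Iterative refinement gives related reductions for powers of norms \cite{AKPS,CY}. Our smoothing is the log-Laplace construction underlying the entropic barrier of Bubeck and Eldan \cite{BE}. The exact relation between submodularity and the nonlinear Markov property goes back to Cipriani and Grillo \cite{CG}.

\paragraph{Hardness and dichotomies.}
Kyng and Zhang proved hardness for several specific structured linear systems \cite{KZ}. Later reductions treat simplicial Laplacians \cite{DKPZ} and two-commodity flow \cite{DKZ}. Decomposing equations into additions, as in Step~5, is standard in this line of work, and the correspondence between quadratic forms and simplices is Fiedler's \cite{Fie}. The new point is that a hard gadget can be extracted from every energy that fails the criterion. The form of our theorem is modeled on dichotomies for valued constraint satisfaction \cite{TZ}, which separate polynomial time from NP-hardness.

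\subsection{Organization}
Section~\ref{sec:prelim} lists the background we use. Step~1 is in Section~\ref{sec:local}, Steps~2--3 are in Section~\ref{sec:solver}, and Steps~4--5 are in Section~\ref{sec:hard}. Section~\ref{sec:apps} applies the criterion to concrete models. Appendix~\ref{app:oracle} implements the constant-dimensional numerical computations.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Local energies.}
Unadorned norms are Euclidean. Let $Z_k:=\{g\in\R^k:\ip g\1=0\}$; all subgradients of a local energy lie in $Z_k$. Put
\[
q(y):=\frac1{2k}\sum_{i<j}(y_i-y_j)^2,
\]
so that $q(y)=\norm y^2/2$ on $Z_k$. A local energy $h$ is \emph{$\sigma$-strongly convex} if $h-\sigma q$ is convex. It is \emph{submodular} if $h(y\vee z)+h(y\wedge z)\le h(y)+h(z)$, where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. Convex functions of a difference $y_i-y_j$ are submodular, and hence so is $q$. The symbol $\asymp$ denotes equality up to constant factors.

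\begin{lemma}\label{lem:basic}
Nonnegative combinations of $\kappa$-Markov energies are $\kappa$-Markov. If $\kappa\ge1$ and $\Delta_f(x;u_+)\le\kappa\Delta_f(x;u)$ for all $x,u$, then $f$ is $\kappa$-Markov. Submodular local energies are $1$-Markov.
\end{lemma}

\begin{proof}
The first claim follows from linearity of $\Delta_f$ in $f$. The second holds because $\Delta_f(x;\cdot)$ is convex and vanishes at $0$. For the third, let $v=u-u_+$. Submodularity for the pairs $(x+u,x)$ and $(x-u,x)$ gives
\[
f(x+u_+)+f(x+v)\le f(x+u)+f(x),\qquad f(x-v)+f(x-u_+)\le f(x-u)+f(x).
\]
Adding these yields $\Delta_f(x;u_+)+\Delta_f(x;v)\le\Delta_f(x;u)$, and $\Delta_f(x;v)\ge0$.
\end{proof}

\paragraph{Semialgebraic functions.}
\emph{Definable} means described by a first-order formula over the reals with integer coefficients. We use the following facts \cite{BCR,vdD}.
\begin{enumerate}[label=(S\arabic*)]
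\item Quantifiers can be eliminated effectively. Hence sentences are decidable, and a value of a fixed definable function at a rational point can be compared with a rational number in polynomial time. Bisection then approximates the value.
\item A definable family of nonempty sets has a definable choice function.
\item A definable function of one variable $t$ is bounded in absolute value by a power of $t$ for all large $t$. A continuous definable function on $\R^k$ has polynomial growth.
\end{enumerate}

\paragraph{Self-concordance.}
For a smooth convex $\varphi$, write $\norm u_x^2:=u^\top\nabla^2\varphi(x)u$. The function is \emph{self-concordant} if $|\nabla^3\varphi(x)[u,u,u]|\le2\norm u_x^3$. With $t=\norm u_x$, the standard estimates \cite[Section~4.1]{Nes} are
\begin{align}
\varphi(x+u)-\varphi(x)-\ip{\nabla\varphi(x)}u&\ge t-\log(1+t),\label{eq:sc-low}\\
\varphi(x+u)-\varphi(x)-\ip{\nabla\varphi(x)}u&\le t^2&&(t\le1/2),\label{eq:sc-up}\\
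\tfrac12\norm v_x\le\norm v_{x+u}\le2\norm v_x,\quad
|\ip{\nabla\varphi(x+u)-\nabla\varphi(x)}v|&\le2t\norm v_x&&(t\le1/2).\label{eq:sc-stable}
\end{align}

\section{From Second Differences to Graphs}\label{sec:local}

Here we translate Definition~\ref{def:markov} into a statement about approximate subgradients, and then into an approximation by a graph. This is Step~1.

\subsection{The width seminorm}

Let $h$ be a $\sigma$-strongly convex local energy with $\sigma>0$, and fix $x\in\R^k$. For $g\in Z_k$ and $u\in\R^k$, define
\[
\gamma_x(g):=\sup_v\bigl\{\ip gv-h(x+v)+h(x)\bigr\},\qquad
A_x:=\{g:\gamma_x(g)\le1\},\qquad
N_x(u):=\max_{g,g'\in A_x}\ip{g-g'}u .
\]
The function $\gamma_x$ is convex and nonnegative. Let $g_0\in\partial h(x)$ and $L_x:=\max_{\norm v\le1}(h(x+v)-h(x))$. Taking $v=g/\norm g$ for the lower bound and using strong convexity for the upper bound,
\begin{equation}\label{eq:gap-bounds}
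\norm g-L_x\le\gamma_x(g)\le\norm{g-g_0}^2/(2\sigma).
\end{equation}
So $A_x$ is a convex body in $Z_k$, and $N_x$ is a seminorm with kernel $\R\1$. Since $\gamma_x(g_0)=0$, convexity also gives
\begin{equation}\label{eq:levels}
\{\gamma_x\le t\}\subseteq g_0+t(A_x-g_0)\qquad(t\ge1).
\end{equation}

\begin{lemma}[Widths and second differences]\label{lem:width}
For every $u$, we have $N_x(u)\le\Delta_h(x;u)+2$. If $\Delta_h(x;u)\ge1$, then $N_x(u)\ge1/2$. Consequently, if $h$ is $\kappa$-Markov, then $N_x(u_+)\le6\kappa N_x(u)$.
\end{lemma}

\begin{proof}
For $g,g'\in A_x$, add the inequalities $\ip gu\le h(x+u)-h(x)+1$ and $-\ip{g'}u\le h(x-u)-h(x)+1$. This proves the first claim.

For the second, let $D(v)=h(x+v)-h(x)-\ip{g_0}v\ge0$. Since $D(u)+D(-u)\ge1$ and $N_x$ is even, we may assume $D(u)\ge1/2$. Then $t/2\le D(tu)+1$ for all real $t$: this is clear for $t\le2$, and $D(tu)\ge tD(u)$ for $t\ge1$. By the Hahn--Banach theorem, there is $g_1$ with $\ip{g_1}u=1/2$ and $\ip{g_1}v\le D(v)+1$ for all $v$. Translation invariance forces $g_1\in Z_k$. Both $g_0$ and $g_0+g_1$ lie in $A_x$, so $N_x(u)\ge1/2$.

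Finally, $N_x(u)<1/2$ implies $\Delta_h(x;u)<1$. The Markov property gives $\Delta_h(x;u_+/\kappa)<1$, and so $N_x(u_+)\le3\kappa$. Homogeneity completes the proof.
\end{proof}

\subsection{Approximation by a graph}

\begin{lemma}[Bounded truncation gives a graph]\label{lem:graph}
Let $N$ be a seminorm on $\R^k$ with kernel $\R\1$ and $N(u_+)\le\kappa N(u)$ for all $u$. Set $c_{ij}:=\min\{N(u):u_i-u_j=1\}$. Then
\[
\frac1{k^2}\sum_{i<j}c_{ij}|u_i-u_j|\le N(u)\le2k\kappa^3\sum_{i<j}c_{ij}|u_i-u_j|.
\]
\end{lemma}

\begin{proof}
Each summand is at most $N(u)$, which gives the first inequality. For the second, note that $(u-t\1)_+$ and $u\wedge t\1$ have seminorm at most $\kappa N(u)$ for every $t$.

For an ordered pair $(i,j)$, let $v$ attain $c_{ij}$. Among the coordinate values of $v$ in $[v_j,v_i]$, there are consecutive ones $a<b$ with $b-a\ge1/k$. The set $S_{ij}=\{l:v_l\ge b\}$ contains $i$ but not $j$, and
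\[
(b-a)\1_{S_{ij}}=(v-a\1)_+-(v-b\1)_+ .
\]
Thus $N(\1_{S_{ij}})\le2k\kappa c_{ij}$.

Every nonempty proper subset $S$ equals $\bigcup_{i\in S}\bigcap_{j\notin S}S_{ij}$. The indicator of an intersection or a union is a single truncation of the sum of the indicators. Hence $N(\1_S)\le2k\kappa^3\sum_{i\in S,j\notin S}c_{ij}$. Up to a constant vector, $u$ is the integral of the indicators of its superlevel sets. Integrating the last bound proves the lemma.
\end{proof}

\section{The Solver for Quasi-Markov Energies}\label{sec:solver}

We now perform Steps~2--3. In this section the weights are absorbed into the energies, and implicit constants may depend on the constants $k$ and $p$ below.

\begin{theorem}[Almost-linear-time solver]\label{thm:solver}
Fix $k$ and $p$, and let $U$ and $s$ be as in Definition~\ref{def:model}. Suppose that every $f_e$ has arity at most $k$, is $\kappa$-Markov for a given $\kappa=m^{o(1)}$, and satisfies $|f_e(y)|\le(U(1+\norm y))^p$. Suppose also that $f_e$ can be evaluated at a rational point within $2^{-b}$ in time polynomial in $b$, $\log U$, and the length of the point. Then a $U$-solution with $\log^{O(1)}m$-bit coordinates can be computed deterministically in $m^{1+o(1)}$ time.
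\end{theorem}

\subsection{Entropic smoothing}

For a $\sigma$-strongly convex local energy $h$ of arity $k$, with conjugate $h^*$, define
\begin{equation}\label{eq:smooth}
\varphi(x):=\log\int_{Z_k}e^{\ip gx-h^*(g)}\,dg=h(x)+\log\int_{Z_k}e^{-\gamma_x(g)}\,dg .
\end{equation}
By \eqref{eq:gap-bounds}, the integral is finite for every $x$. So $\varphi$ is a smooth local energy.

\begin{lemma}[Properties of the smoothing]\label{lem:smooth}
The function $\varphi$ is self-concordant, its Hessian norm satisfies $\norm u_x\asymp N_x(u)$ with constants depending only on $k$, and
\[
\tfrac{k-1}2\log(2\pi\sigma)\le\varphi(x)-h(x)\le(k-1)\log(1+L_x)+O(1).
\]
\end{lemma}

\begin{proof}
Let $g$ be random with density proportional to $e^{-\gamma_x}$. Differentiating \eqref{eq:smooth} shows that the first three derivatives of $\varphi$ in direction $u$ are the mean, the variance, and the third central moment of $\ip gu$. This variable is log-concave. A centered log-concave variable $X$ satisfies $|\mathbb EX^3|\le2(\mathbb EX^2)^{3/2}$ \cite[Lemma~2]{BE}, which proves self-concordance.

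By \eqref{eq:levels}, $\vol\{\gamma_x\le j\}\le j^{k-1}\vol A_x$ for integers $j\ge1$. Summing over $j$,
\begin{equation}\label{eq:volume}
e^{-1}\vol A_x\le\int e^{-\gamma_x}\le\int\max\{1,\gamma_x\}^2e^{-\gamma_x}\le O(1)\vol A_x .
\end{equation}
Also by \eqref{eq:levels}, $|\ip{g-g_0}u|\le\max\{1,\gamma_x(g)\}N_x(u)$. Hence the variance is $O(N_x(u)^2)$.

Conversely, choose $g^\pm\in A_x$ with $\ip{g^+-g^-}u=N_x(u)$. The sets $g^\pm+\frac14(A_x-g^\pm)$ lie in $A_x$, and each has probability $\Omega(1)$ by \eqref{eq:volume}. The values of $\ip gu$ on the two sets differ by at least $N_x(u)/2$. So the variance is $\Omega(N_x(u)^2)$.

The lower bound on $\varphi-h$ follows by integrating the Gaussian bound from \eqref{eq:gap-bounds}. The upper bound follows from \eqref{eq:volume}, since $A_x$ lies in the ball of radius $1+L_x$.
\end{proof}

\subsection{Regularization and local queries}

Fix a root $o\in V$ and normalize potentials by $x_o=0$. For every $v\ne o$, add a term on $(o,v)$ with energy zero. This increases $m$ by a constant factor. Enlarging $U$ only strengthens the required guarantee, so we may assume that $U\ge m$ still holds and that $U$ exceeds a large constant. Set
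\[
\lambda:=\frac1{kmU^3},\qquad\tP(x):=\cP(x)+\lambda\sum_eq(x_e).
\]
We have $\cP\le\tP$ everywhere, and $\tP\le\cP+1/(2U)$ on the box $\norm x_\infty\le U$. It therefore suffices to minimize $\tP$ within $1/(2U)$. Convexity, the growth assumption, and the added terms give
\begin{equation}\label{eq:coercive}
\tP(x)\ge\tP(0)-U^{O(1)}\norm x+\lambda\norm x^2/4 .
\end{equation}
Thus $\tP$ has a minimizer $x^\star$ with $\norm{x^\star}\le U^{O(1)}$, and we know a power of two $\mu_0=U^{O(1)}$ with $\mu_0\ge\max\{1,\tP(0)-\tP(x^\star)\}$.

For $\mu\in[U^{-3},\mu_0]$, let $\varphi_e$ be the smoothing of $h_e:=(f_e+\lambda q)/\mu$. Each $h_e$ is $\kappa$-Markov by Lemma~\ref{lem:basic}. Define
\[
\Psi_\mu(x):=\sum_e\varphi_e(x_e)-\ip sx/\mu .
\]
Lemma~\ref{lem:smooth} gives a constant $C_1$ such that, for all these $\mu$ and all normalized $x$,
\begin{equation}\label{eq:sandwich}
-C_1m\log U\le\Psi_\mu(x)-\tP(x)/\mu\le C_1m\log\bigl(U(1+\norm x)\bigr).
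\end{equation}

The next lemma makes Lemmas~\ref{lem:width}, \ref{lem:graph}, and~\ref{lem:smooth} effective. It is proved in Appendix~\ref{app:oracle}.

\begin{lemma}[Local query]\label{lem:oracle}
There is a known $\beta=O(\kappa^3)$ with the following property. Given $e$, $\mu$, an accuracy $\xi\in[U^{-O(1)},1/2]$, and a point $y$ with $O(\log U)$-bit dyadic coordinates, one can compute a zero-sum vector $\hat g_e$ and positive capacities $c_{ij}$ such that $G_e(u):=\sum_{i<j}c_{ij}|u_i-u_j|$ satisfies
\[
|\ip{\hat g_e-\nabla\varphi_e(y)}u|\le\xi\norm u_y,\qquad
\norm u_y\le G_e(u)\le\beta\norm u_y\qquad(\forall u).
\]
The outputs are $O(\log U)$-bit dyadic numbers. The computation is deterministic and takes $\xi^{-O(1)}\log^{O(1)}U$ time.
\end{lemma}

\subsection{Descent along cuts}

We use the following data structure as a black box.

\begin{theorem}[Min-ratio cuts {\cite[Definition~5.2 and Theorem~5.4]{BCK}}]\label{thm:ds}
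Consider a dynamic connected multigraph with $O(m)$ edges and total variation $G(u)=\sum_{vv'}c_{vv'}|u_v-u_{v'}|$. It carries a zero-sum gradient $\hat g$, a potential $x$, and a threshold $\delta>0$. Capacities, their inverses, and gradient entries are at most $\exp(\log^{O(1)}m)$. For some $\alpha=m^{o(1)}$, there is a deterministic data structure with $m^{1+o(1)}$ initialization time and $m^{o(1)}$ amortized time per operation that supports the following.
\begin{enumerate}[label=(\roman*)]
\item Insert or delete an edge, add a multiple of $\ee_v-\ee_{v'}$ to $\hat g$, or read $x_v$.
\item Return $a=\ip{\hat g}{\1_C}\le0$ and $b\ge G(\1_C)$ for an implicit cut $C$, where $a/b\le\alpha^{-1}\min_u\ip{\hat g}u/G(u)$.
\item \emph{Toggle}: for $0<\eta\le1/b$, add $\eta\1_C$ to $x$, up to a constant vector. Report every edge for which $c_{vv'}(x_v-x_{v'})$ has changed by at least $\delta$ since the edge was inserted or last reported.
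\end{enumerate}
A total of $t$ toggles report at most $m^{o(1)}t/\delta$ edges.
\end{theorem}

Set
\[
\tau:=\frac1{8\alpha\beta},\qquad\xi:=\frac\tau{12},\qquad\delta:=\frac\xi{k^2}.
\]
The data structure stores the union of the graphs $G_e$, so $G(u)=\sum_eG_e(u_e)$, and the gradient $\hat g=\sum_e\hat g_e-s/\mu$. To \emph{refresh} $e$, read $\bar x_e:=x_e$, apply Lemma~\ref{lem:oracle} at $\bar x_e$, insert the new edges, delete the old ones, and update $\hat g$. This takes $O(1)$ data structure operations. The terms $(o,v)$ keep the graph connected.

\begin{algorithm}[ht]
\caption{Solver for quasi-Markov networks}\label{alg:main}
\begin{algorithmic}[1]
\State $x\gets0$.
\For{$\mu=\mu_0,\ \mu_0/2,\ \dots,\ U^{-3}$}
\State Query every term at $x$ and initialize the data structure.
\While{the returned pair satisfies $a<0$ and $a\le-\tau b$}
\State Toggle with the power of two $\eta$ for which $\tau/32<\eta b\le\tau/16$.
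\State Refresh each term that has a reported edge.
\EndWhile
\State Read $x$ from the data structure.
\EndFor
\State \Return $x$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Progress and termination]\label{lem:progress}
Each toggle decreases $\Psi_\mu$ by at least $\tau^2/64$. When the inner loop stops, $\Psi_\mu(x)\le\inf\Psi_\mu+m$.
\end{lemma}

\begin{proof}
Whenever the loop condition is tested, the reporting rule ensures
\[
\norm{x_e-\bar x_e}_{\bar x_e}\le G_e(x_e-\bar x_e)\le k^2\delta=\xi\qquad(\forall e).
\]
By Lemma~\ref{lem:oracle} and \eqref{eq:sc-stable}, it follows for all $u$ that
\begin{equation}\label{eq:stale}
|\ip{\hat g-\nabla\Psi_\mu(x)}u|\le3\xi G(u)=\frac\tau4G(u),\qquad
\frac{G(u)}{2\beta}\le\sum_e\norm{u_e}_{x_e}\le2G(u).
\end{equation}

For a toggle, put $u=\eta\1_C$ and $r=\eta b$. Then $G(u)\le r\le\tau/16$ and $\ip{\hat g}u\le-\tau r$. By \eqref{eq:sc-up} and \eqref{eq:stale},
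\[
\Psi_\mu(x+u)-\Psi_\mu(x)\le-\tau r+\tau r/4+4r^2\le-\tau r/2\le-\tau^2/64 .
\]

When the loop stops, Theorem~\ref{thm:ds}(ii) gives $\ip{\hat g}u\ge-\alpha\tau G(u)$ for all $u$. Write $t_e=\norm{u_e}_{x_e}$. By \eqref{eq:stale},
\[
\ip{\nabla\Psi_\mu(x)}u\ge-2\alpha\tau G(u)\ge-\tfrac12\sum_et_e .
\]
Now \eqref{eq:sc-low} yields $\Psi_\mu(x+u)-\Psi_\mu(x)\ge\sum_e\bigl(t_e/2-\log(1+t_e)\bigr)\ge-m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
At the end of the phase with parameter $\mu$, we have $\Psi_\mu(x)\le\Psi_\mu(x^\star)+m$. Apply the lower bound in \eqref{eq:sandwich} at $x$ and the upper bound at $x^\star$. This gives
\begin{equation}\label{eq:phase}
\tP(x)-\tP(x^\star)\le C_2\,\mu m\log U
\end{equation}
for a constant $C_2$. For $\mu=U^{-3}$ the right side is at most $1/(2U)$, which proves correctness.

Each phase starts with $\tP(x)-\tP(x^\star)=O(\mu m\log U)$, by the choice of $\mu_0$ or by \eqref{eq:phase} for the preceding phase. Then \eqref{eq:coercive} gives $\norm x\le U^{O(1)}$, and \eqref{eq:sandwich} gives $\Psi_\mu(x)-\inf\Psi_\mu=O(m\log U)$. So the phase has $O(\tau^{-2}m\log U)$ toggles.

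Since $\Psi_\mu$ decreases during the phase, \eqref{eq:sandwich} and \eqref{eq:coercive} keep all iterates bounded by $U^{O(1)}$. Every step length is a power of two in $[U^{-O(1)},U^{O(1)}]$, because $G(\1_C)\le b\le\norm{\hat g}_1/\tau$. Thus all iterates have $O(\log U)$ bits, as Lemma~\ref{lem:oracle} requires.

There are $O(\log U)$ phases, and $\tau^{-1}$, $\xi^{-1}$, $\delta^{-1}$ are all $m^{o(1)}$. Hence there are $m^{1+o(1)}$ toggles and refreshes in total, each costing $m^{o(1)}$ amortized time.
\end{proof}

\section{Hardness for All Remaining Energies}\label{sec:hard}

This section contains Steps~4--5. It begins with a fact about Euclidean simplices, uses that fact to build levers, and ends with the reduction.

\subsection{Flat simplices have flat triangles as minors}

Let $\mathbf p=(p_1,\dots,p_k)$ be affinely independent points in a Euclidean space. For $u\in\R^k$, let $\norm u_{\mathbf p}$ be the length of the gradient of the affine function on their affine hull that takes the value $u_i$ at $p_i$.

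To \emph{contract} $i$ and $j$, project orthogonally along $p_i-p_j$. This merges the two points and leaves $k-1$ affinely independent points. A \emph{minor} $\mathbf p'=(p'_1,\dots,p'_{k'})$ is the result of zero or more contractions. It comes with a surjection $\nu:[k]\to[k']$. For $y\in\R^{k'}$ we have $\norm{y\circ\nu}_{\mathbf p}=\norm y_{\mathbf p'}$, because the gradient is orthogonal to every contracted direction.

\begin{lemma}[Excluded flat triangles]\label{lem:minor}
For every $k$ and $\omega\in(0,\pi/2]$, there is $K$ with the following property. If every triangle in every minor of $\mathbf p$ has all angles at most $\pi-\omega$, then $\norm{u_+}_{\mathbf p}\le K\norm u_{\mathbf p}$ for all $u$.
\end{lemma}

\begin{proof}
We find a spanning tree on the points whose $k-1$ unit edge vectors span a parallelepiped of volume at least $v(k,\omega)>0$. This suffices. Indeed, the matrix of these vectors then has condition number bounded in terms of $k$ and $\omega$. So $\norm u_{\mathbf p}$ is comparable to the maximum of $|u_i-u_j|/\norm{p_i-p_j}$ over tree edges, and truncation does not increase this maximum.

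We use induction on $k$, the case $k=2$ being trivial. Let $ij$ be a shortest segment and put $t=\sin(\omega/2)$. We claim that every other segment makes an angle with $ij$ whose sine is at least $t^2/2$.

First consider a segment $il$; the case $jl$ is symmetric. In the triangle $ijl$, the angle at $l$ is the smallest, and the angles at $i$ and $l$ sum to at least $\omega$. So the angle at $i$ lies in $[\omega/2,\pi-\omega]$, and its sine is at least $t$.

Next consider a segment $ll'$ disjoint from $ij$. Let $a$ and $b$ be the unit vectors along $p_j-p_i$ and $p_{l'}-p_l$, with $l,l'$ labeled so that $\ip ab\le0$. Put $\varepsilon=\norm{a+b}$. Contract $i$ and $l$, and call the projection $\Pi$. The previous case gives $\norm{\Pi a}\ge t$. If $\varepsilon<t$, the angle between $\Pi a$ and $-\Pi b$ is acute and has sine at most $\varepsilon/t$. Its supplement is an angle of the triangle formed by the merged point and the images of $p_j$ and $p_{l'}$. The hypothesis therefore gives $\varepsilon/t\ge\sin\omega\ge t$. In either case $\varepsilon\ge t^2$. The sine of the angle between $a$ and $b$ is at least $\varepsilon/\sqrt2$, which proves the claim.

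Now contract $ij$ and take the tree supplied by induction. Lift each of its edges to a segment of $\mathbf p$, and add $ij$. The new volume is the old one times the product of $k-2$ sines, so it is at least $v(k-1,\omega)(t^2/2)^{k-2}$.
\end{proof}

\subsection{Levers and stops}

A \emph{tilt} of a local energy $f$ is a function
\[
h(u)=w\bigl(f(x+u)-f(x)\bigr)+\lambda q(u)-\ip gu,
\qquad w>0,\ \lambda\ge0,\ x\in\R^k,\ g\in Z_k .
\]

\begin{definition}[Lever]\label{def:lever}
A \emph{lever of quality $Q$ and scale $\rho>0$} for $f$ consists of a tilt $h$, a vector $\zeta\in Z_k$, a surjection $\nu:[k]\to[k']$, distinct $a,b,c\in[k']$, a ratio $\theta\in(0,1)$, and a vector $d\in\R^{k'}$ such that:
\begin{enumerate}[label=(L\arabic*)]
\item $h(u)\ge|\ip\zeta u|-1/Q$ for all $u\in\R^k$;
\item $\rho\ip\zeta{y\circ\nu}=y_b-(1-\theta)y_a-\theta y_c$ for all $y\in\R^{k'}$;
\item $d_a=0$, $d_b=\theta d_c$, $d_c=\rho/(\theta(1-\theta))$, and $h(t\,d\circ\nu)\le1/Q$ for $|t|\le1$.
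\end{enumerate}
\end{definition}

The first two conditions penalize violations of the averaging constraint. The third lets the lever swing through a sufficient range almost for free.

\begin{proposition}[Existence of levers]\label{prop:lever}
If $f$ is not quasi-Markov, then for every $Q\ge1$ it has a lever of quality $Q$, at some scale.
\end{proposition}

\begin{proof}
Choose $\omega\in(0,\pi/2)$ with $\tan\omega<1/(16kQ)$. Let $K$ be given by Lemma~\ref{lem:minor}, and let $K'>\max\{1,6kK\}$. There are $x,u$ with $\Delta_f(x;u)<\Delta_f(x;u_+/K')$. This strict inequality survives the addition of a small positive multiple of $q$. After scaling, we obtain a strongly convex $h_0=wf+\lambda q$ with
\[
\Delta_{h_0}(x;u)<1<\Delta_{h_0}(x;u_+/K').
\]
Form $A_x$ and $N_x$ for $h_0$. Lemma~\ref{lem:width} gives $N_x(u)\le3$ and $N_x(u_+)\ge K'/2$.

\paragraph{An ellipsoidal model.}
By John's theorem, $g+E\subseteq A_x\subseteq g+kE$ for some $g\in Z_k$ and some origin-centered ellipsoid $E$ in $Z_k$. Its support function $\norm\cdot_E$ satisfies $2\norm v_E\le N_x(v)\le2k\norm v_E$. Hence $\norm{u_+}_E>K\norm u_E$. The tilt $h_1(v):=h_0(x+v)-h_0(x)-\ip gv$ satisfies
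\begin{equation}\label{eq:tilt}
h_1(v)\ge\norm v_E-1\quad(\forall v),\qquad h_1(v)\le2\quad\text{if }\norm v_E<1/(4k).
\end{equation}
The first bound holds because $g+E\subseteq A_x$. For the second, $N_x(v)<1/2$ gives $\Delta_{h_0}(x;v)<1$, and $h_1(v)=\Delta_{h_0}(x;v)-h_1(-v)$.

\paragraph{A flat triangle.}
Give $Z_k$ the Euclidean structure with unit ball $E$, and take $p_i=\ee_i-\ee_k$. Then $\norm\cdot_{\mathbf p}=\norm\cdot_E$. By Lemma~\ref{lem:minor}, some minor $(\mathbf p',\nu)$ contains a triangle $p'_ap'_bp'_c$ whose angle at $p'_b$ exceeds $\pi-\omega$. Let $\ell$ be the length of its side $p'_ap'_c$. Let $(1-\theta)p'_a+\theta p'_c$ be the foot of the altitude from $p'_b$, and let $\eta>0$ be the length of this altitude. The other two angles are smaller than $\omega$, so $\theta\in(0,1)$ and
\[
\eta\le\min\{\theta,1-\theta\}\,\ell\tan\omega\le2\theta(1-\theta)\,\ell\tan\omega .
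\]
The altitude vector $z=p'_b-(1-\theta)p'_a-\theta p'_c\in Z_k$ satisfies $|\ip zv|\le\eta\norm v_E$. Contracted directions pair to zero with $y\circ\nu$, so $\ip z{y\circ\nu}=y_b-(1-\theta)y_a-\theta y_c$.

\paragraph{The lever.}
Set $h=h_1/(2Q)$, $\rho=2Q\eta$, and $\zeta=z/\rho$. Then (L2) holds, and (L1) follows from \eqref{eq:tilt}. Consider the affine function with gradient parallel to $p'_c-p'_a$ that vanishes at $p'_a$ and equals $\rho/(\theta(1-\theta))$ at $p'_c$. Let $d$ list its values on $\mathbf p'$. Then $d_b=\theta d_c$, and
\[
\norm{d\circ\nu}_E=d_c/\ell\le4Q\tan\omega<1/(4k).
\]
So (L3) follows from \eqref{eq:tilt}.
\end{proof}

To encode inequalities we use a second gadget. A \emph{stop of quality $Q$ and scale $\rho$} consists of a tilt $h$, a vector $\zeta\in Z_k$, and an index $i$ such that
\[
h(u)\ge\max\{0,\ip\zeta u\}\quad(\forall u),\qquad\zeta_i=-1/\rho,\qquad h(t\ee_i)\le1/Q\quad(0\le t\le\rho).
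\]

\begin{lemma}[Existence of stops]\label{lem:stop}
A local energy that is positively homogeneous of some degree, and not everywhere differentiable, has stops of every quality and every scale.
\end{lemma}

\begin{proof}
Choose $x$ and $i$ such that the $i$th coordinate is not constant on $\partial f(x)$. Let $g^+,g^-\in\partial f(x)$ maximize and minimize it, and put $j=g_i^+-g_i^->0$. The right derivative of $f$ along $\ee_i$ is $g^+_i$. So, for a small enough $\rho_0>0$, we have $f(x+t\ee_i)-f(x)-tg_i^+\le j\rho_0/Q$ on $[0,\rho_0]$. Thus
\[
h(u)=\frac{f(x+u)-f(x)-\ip{g^+}u}{j\rho_0},\qquad\zeta=\frac{g^--g^+}{j\rho_0}
\]
form a stop of scale $\rho_0$. By homogeneity, $u\mapsto h(\rho_0u/\rho)$ is again a tilt of $f$. Together with $\rho_0\zeta/\rho$, it forms a stop of scale $\rho$.
\end{proof}

\subsection{The reduction}

\begin{definition}[Linear feasibility]\label{def:lin}
An instance with bound $B\ge2$ consists of an integer matrix $M$ with $n\le B$ nonzero entries and no zero row or column, and an integer vector $b$. All entries have magnitude at most $B$. It is promised that $Mz=b$ has a solution with $\norm z_\infty\le B$. The task is to find $z$ with $\norm{Mz-b}_\infty\le1/B$. In the \emph{nonnegative} version, both the promised solution and the output satisfy $z\ge0$.
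\end{definition}

With $B=n^{O(1)}$, the first version includes solving any nonsingular system with polynomially bounded integer entries and condition number to inverse-polynomial accuracy. The nonnegative version is linear programming in standard feasibility form.

\begin{theorem}[Hardness]\label{thm:hard}
Let $\Gamma$ be a finite set of semialgebraic local energies, one of which is not quasi-Markov. Given a linear feasibility instance, one can construct a $\Gamma$-network with $O(n\log B)$ terms and $U=B^{O(1)}$ such that the network has a global minimizer in $[-U,U]^V$, and any $U$-solution yields a solution of the instance. Construction and decoding are deterministic and take $n\log^{O(1)}B$ time.

If $\Gamma$ also contains an energy as in Lemma~\ref{lem:stop}, possibly the same one, then this holds for the nonnegative version too.
\end{theorem}

\begin{proof}
Let $Q=B^C$, where $C$ is a large constant chosen at the end. Implicit constants depend only on $\Gamma$, except that the exponent of $B$ in $U$ also depends on $C$.

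\paragraph{Polynomially bounded gadgets.}
A lever of quality $Q$ is also a lever of every smaller quality. So one choice of the discrete data $(\nu,a,b,c)$ works for all $Q$. The remaining conditions in Definition~\ref{def:lever} are first-order. By (S2), we can choose all real parameters as definable functions of $Q$, including the scale $\rho=\rho(Q)$. In the nonnegative version, do the same for a stop of quality $Q$ and scale $\rho(Q)$.

By (S3), all these parameters, and also $1/w$ and $1/\rho$, are $Q^{O(1)}$. By (S1), they can be computed to $O(\log Q)$ bits in $\log^{O(1)}Q$ time. Multiply each tilt by a factor in $[1,2]$ so that its weight $w$ becomes a power of two. The defining inequalities remain true with $2/Q$ in place of $1/Q$.

\paragraph{Realizing a tilt.}
Let $y\in\R^{k'}$ be the potentials of $k'$ vertices, not necessarily distinct. Add $k$ private vertices with potentials $Y\in\R^k$ and the energy
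\begin{equation}\label{eq:realize}
h(Y-x)+Q(1+\norm\zeta^2)\,\norm{Y-x-y\circ\nu}^2 ,
\end{equation}
where $x$ is the base point of the tilt. Up to an additive constant, this consists of one term from $\Gamma$, some ordinary edges, and a zero-sum demand. At $Y=x+y\circ\nu$ it equals $h(y\circ\nu)$.

For a lever and an arbitrary $Y$, write $Y-x=y\circ\nu+r$. Then \eqref{eq:realize} is at least
\[
|\ip\zeta{y\circ\nu}|-\frac2Q-\norm\zeta\norm r+Q\norm\zeta^2\norm r^2\ge|\ip\zeta{y\circ\nu}|-\frac3Q .
\]
For a stop, the same calculation gives $\max\{0,\ip\zeta{y\circ\nu}\}-1/Q$. In each lever, the vertices for indices other than $a,b,c$ are new internal vertices.

\paragraph{Three constraints.}
Denote network potentials by $X$, and fix a ground vertex $o$ with $X_o=0$. Say that a gadget \emph{enforces} a nonnegative expression in its terminal potentials if two conditions hold. First, its energy is always at least the expression minus $O(1/Q)$. Second, if the expression vanishes and the terminal potentials lie in $[-\rho,\rho]$, then internal potentials of size $Q^{O(1)}$ make the energy $O(1/Q)$.

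\emph{Addition.} We enforce $|X_3-X_1-X_2|/\rho$ using internal vertices $1',2'$ and three levers, with $(a,b,c)$ placed at $(1',1,o)$, $(o,2,2')$, and $(1',3,2')$. Their residuals are
\[
X_1-(1-\theta)X_{1'},\qquad X_2-\theta X_{2'},\qquad X_3-(1-\theta)X_{1'}-\theta X_{2'} .
\]
The third minus the other two is $X_3-X_1-X_2$, which gives the first condition. For the second, set $X_{1'}=X_1/(1-\theta)$ and $X_{2'}=X_2/\theta$. All residuals vanish, and each lever has $|y_c-y_a|\le\rho/(1-\theta)+\rho/\theta=d_c$. So we can take $y=y_a\1+td$ with $|t|\le1$ and apply (L3).

\emph{Constants.} The edge with demand $Q((X_v-X_o)/\rho-t)^2$ enforces $|X_v/\rho-t|$.

\emph{Nonnegativity.} A stop with index $i$ attached to $v$ and all other indices attached to $o$ enforces $\max\{0,-X_v\}/\rho$.

\paragraph{Encoding the instance.}
Introduce the variables $z_j$, a variable constrained to equal $1$, and the constant $0$. By repeated doubling, form the multiples of these variables by all powers of two up to $B$. In each row of $Mz-b=0$, move the negative coefficients to the other side. Expand the coefficients in binary, and accumulate each side one summand at a time. Finally, equate the two sides by an addition with $0$.

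Including the nonnegativity constraints when present, this gives $J=O(n\log B)$ constraints of the three types. In the promised solution, every variable has magnitude at most $H:=2B^3$. Conversely, suppose every constraint holds within $\varepsilon$. Errors at most double in each of the $\log_2B$ doubling steps and add up along the sums, so $\norm{Mz-b}_\infty\le B^{O(1)}\varepsilon$. In the nonnegative version, the same bound holds for $z_+$.

Represent each variable by a vertex $v$ with value $HX_v/\rho$, and represent $0$ by $o$. Let $\mathcal E$ be the sum of the gadget energies, and let $\mathcal V$ be the sum of the enforced expressions. Then $\mathcal E\ge\mathcal V-O(J/Q)$ everywhere. The promised solution gives a point $X^\circ$ with $\mathcal E(X^\circ)=O(J/Q)$ and $\norm{X^\circ}\le Q^{O(1)}$.

\paragraph{Rounding.}
Choose $\Lambda=Q^{-O(1)}$ small enough that $\Lambda\norm{X^\circ}^2\le1/Q$, and add the edges $2\Lambda\sum_v(X_v-X_o)^2$. Round the edge weights upward, and the demands, to multiples of $1/U$. Adjust the demand at $o$ so that the sum remains zero. For a large enough $U=Q^{O(1)}$, rounding changes the energy by at most
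\[
Q^{O(1)}U^{-1}(1+\norm X^2)\le1/Q+\Lambda\norm X^2 .
\]
Up to an additive constant, the resulting objective therefore satisfies
\[
\cP(X)\ge\mathcal V(X)+\Lambda\norm X^2-O(J/Q),\qquad\cP(X^\circ)=O(J/Q).
\]
So $\cP$ has a minimizer. Moreover, every $X$ with $X_o=0$ and $\cP(X)\le\cP(X^\circ)+1/U$ has $\norm X\le Q^{O(1)}$ and $\mathcal V(X)=O(J/Q)$. Take $U$ larger than this norm bound and all coefficients. Then the box contains $X^\circ$ and a minimizer. Any $U$-solution, shifted so that $X_o=0$, satisfies all constraints within $\varepsilon=O(HJ/Q)$.

For large $C$, the decoded vector has residual at most $1/(2B)$. Computing it from $O(\log B)$-bit approximations of $X$ and $\rho$ adds at most $1/(2B)$.
\end{proof}

We can now give the formal version of Theorem~\ref{thm:intro}.

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
Let $\Gamma$ be a finite set of semialgebraic local energies. If all of them are quasi-Markov, then $U$-solutions of $\Gamma$-networks can be computed deterministically in $m^{1+o(1)}$ time. Otherwise, the reduction of Theorem~\ref{thm:hard} applies. In that case an $m^{c+o(1)}$-time algorithm for $\Gamma$-networks, with $c\ge1$, gives an $n^{c+o(1)}$-time algorithm for linear feasibility with $B=n^{O(1)}$. Which case holds can be decided from the defining formulas.
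\end{theorem}

\begin{proof}
In the first case, one constant $\kappa$ works for all of $\Gamma$ and for the edge energy. Facts (S3) and (S1) provide the growth bound and the evaluation routine required by Theorem~\ref{thm:solver}. The second case is Theorem~\ref{thm:hard}. Being quasi-Markov is a first-order sentence, so it is decidable by (S1).
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Submodular Laplacians}

Let $F:2^{[k]}\to\mathbb Q_{\ge0}$ be submodular with $F(\emptyset)=F([k])=0$. Its base polytope is
\[
\mathcal B=\Bigl\{g\in Z_k:\sum_{i\in S}g_i\le F(S)\ \ \forall S\Bigr\},
\]
and its Lov\'asz extension is $\hat F(y)=\max_{g\in\mathcal B}\ip gy$. We use the standard facts that $\hat F(\1_S)=F(S)$ and that every edge of $\mathcal B$ is parallel to some $\ee_i-\ee_j$ \cite{Fuj}. Since $F\ge0$, we have $0\in\mathcal B$ and $\hat F\ge0$.

\begin{theorem}[Classification of submodular Laplacians]\label{thm:submodular}
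Suppose that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $F$ depends on at most two elements;
\item there are $c>0$ and sets $T,H\subseteq[k]$ such that $F(S)=c$ if $S\cap T\ne\emptyset$ and $H\not\subseteq S$, and $F(S)=0$ otherwise.
\end{enumerate}
Then $\hat F^2$ is $1$-Markov, so $\{\hat F^2\}$-networks can be solved in deterministic $m^{1+o(1)}$ time. In all other cases, nonnegative linear feasibility reduces to $\{\hat F^2\}$-networks as in Theorem~\ref{thm:hard}.
\end{theorem}

\begin{proof}
Write $f=\hat F^2$.

\paragraph{The tractable functions.}
In case (a), $f$ is a convex function of one difference. In case (b), $f(y)=\psi(A(y)-I(y))$, where $\psi(t)=c^2t_+^2$, $A(y)=\max_{i\in T}y_i$, and $I(y)=\min_{i\in H}y_i$; if $T$ or $H$ is empty, then $f=0$. Since $\psi$ is nondecreasing,
\begin{align*}
f(y\vee z)+f(y\wedge z)&\le\psi\bigl(A(y)\vee A(z)-I(y)\vee I(z)\bigr)+\psi\bigl(A(y)\wedge A(z)-I(y)\wedge I(z)\bigr)\\
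&\le f(y)+f(z).
\end{align*}
The second inequality is submodularity of a convex function of a difference. In both cases Lemma~\ref{lem:basic} applies.

\paragraph{A vertex with three nonzero entries gives hardness.}
Suppose that $\mathcal B$ has a vertex $g$ with at least three nonzero entries. For $x$ in the interior of its normal cone and small $u$, we have $\Delta_f(x;u)=2\ip gu^2$. Two nonzero entries $g_i,g_j$ have the same sign. A small positive multiple $u$ of $g_j\ee_i-g_i\ee_j$ then satisfies $\ip gu=0\ne\ip g{u_+}$. So $f$ is not quasi-Markov.

Since $\mathcal B$ also contains $0$, it has an edge $gg'$. The normal cone of this edge spans a hyperplane $\{x_l=x_{l'}\}$, and $\ip g\cdot$ does not vanish identically on that hyperplane. Hence the cone contains a point $x$ with $\hat F(x)>0$. At this point, $2\hat F(x)g$ and $2\hat F(x)g'$ are distinct subgradients of $f$. As $f$ is homogeneous of degree two, the second part of Theorem~\ref{thm:hard} applies.

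\paragraph{All other functions satisfy (a) or (b).}
Now suppose that every nonzero vertex has the form $c(\ee_u-\ee_v)$ with $c>0$. If $\dim\mathcal B\le1$, then (a) holds. Otherwise the graph of $\mathcal B$ is $2$-connected by Balinski's theorem. Delete $0$ if it is a vertex, and delete the edge with $0$ in its relative interior if there is one. At most one deletion occurs, so the graph stays connected.

The endpoints of a remaining edge are not parallel, and their difference has only two nonzero entries. Their supports must therefore share exactly one index, at which the entries agree. It follows that all nonzero vertices have the same $c$.

Regard these vertices as arcs $(u,v)$, with tail set $T$ and head set $H$. Then $F(S)=c$ if an arc leaves $S$, and $F(S)=0$ otherwise. To prove (b), suppose for contradiction that $F(S)=0$ while $u\in T\cap S$ and $v\in H\setminus S$. Choose arcs $(u,u')$ and $(v',v)$. No arc leaves $S$, so $v'\notin S$. For $S'=\{u,v'\}$, the first arc leaves $S\cap S'=\{u\}$ and the second leaves $S\cup S'$. Submodularity gives $2c\le F(S)+F(S')\le c$, a contradiction.
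\end{proof}

\begin{remark}[Cut hyperedges of unbounded size]
Large cut hyperedges decompose into terms of arity two. Let $R_e(x)=\max_{v\in e}x_v-\min_{v\in e}x_v$. Whenever $\Lambda\ge w_eR_e(x)$,
\[
\frac{w_e}2R_e(x)^2=\min_{a,b\in\R}\Bigl\{\frac{w_e}2(a-b)^2+\Lambda\sum_{v\in e}\bigl((x_v-a)_++(b-x_v)_+\bigr)\Bigr\}.
\]
For a connected hypergraph with polynomially bounded data, a polynomial $\Lambda$ makes this identity valid on a neighborhood of the sublevel set $\{\cP\le1\}$. By convexity, the two objectives then have the same near-minimizers. So Theorem~\ref{thm:solver} recovers the primal guarantee of \cite{Y26}, with a deterministic algorithm.
\end{remark}

\subsection{Powers of norms and finite elements}

The tractable class extends well beyond submodular energies. The estimate below is of the kind used in iterative refinement \cite{AKPS,CY}; we include a proof to show how the criterion is checked.

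\begin{proposition}\label{prop:norms}
Fix $d\ge1$ and $p,r\in(1,\infty)$. The energy $\norm{(y_i-y_0)_{i=1}^d}_r^p$ is quasi-Markov. If $D\in\R^{d\times(d+1)}$ has kernel $\R\1$ and condition number $K$ on $Z_{d+1}$, then $\norm{Dy}_2^p$ is $O(K)$-Markov.
\end{proposition}

\begin{proof}
Let $\Phi(z)=\norm z_r^p$. We claim that for $v\ne0$,
\begin{equation}\label{eq:norm-diff}
\Delta_\Phi(z;v)\asymp
\begin{cases}
\norm v_r^p,&\norm v_r\ge\norm z_r/2,\\[2pt]
\norm z_r^{p-r}\sum_{i:\,v_i\ne0}(|z_i|+|v_i|)^{r-2}v_i^2,&\norm v_r<\norm z_r/2 .
\end{cases}
\end{equation}
The first case follows from strict convexity, homogeneity, and compactness. For the second, at a point with nonzero coordinates,
\[
v^\top\nabla^2\Phi(z)v=p\norm z_r^{p-r}\Bigl((r-1)\sum_i|z_i|^{r-2}v_i^2+(p-r)\norm z_r^{-r}\bigl(\textstyle\sum_i|z_i|^{r-2}z_iv_i\bigr)^2\Bigr).
\]
By Cauchy--Schwarz, the outer bracket lies between $r-1$ and $p-1$ times $\sum_i|z_i|^{r-2}v_i^2$. Now write $\Delta_\Phi(z;v)=\int_{-1}^1(1-|t|)\,\partial_t^2\Phi(z+tv)\,dt$, omitting coordinates with $z_i=v_i=0$. On this segment $\norm{z+tv}_r\asymp\norm z_r$. Since $r-2>-1$, we also have $\int_{-1}^1(1-|t|)|z_i+tv_i|^{r-2}dt\asymp(|z_i|+|v_i|)^{r-2}$. This proves \eqref{eq:norm-diff}.

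Both expressions in \eqref{eq:norm-diff} are nondecreasing in each $|v_i|$, and the second is $O(\norm z_r^p)$ on its range. So decreasing the $|v_i|$ increases $\Delta_\Phi$ by at most a constant factor. Truncating $u$ does not increase any $|u_i-u_0|$, and Lemma~\ref{lem:basic} gives the first assertion.

For $r=2$, the same comparison holds whenever $\norm v_2$ decreases. Since $q(u_+)\le q(u)$, we have $\norm{Du_+/K}_2\le\norm{Du}_2$. This gives the second assertion.
\end{proof}

For rational $p,r\in(1,\infty)$, Theorem~\ref{thm:solver} therefore applies to bounded-rank hyperedge energies $\min_t\norm{y-t\1}_r^p$, with $t$ represented by an extra vertex. It also applies to the piecewise-linear finite element $p$-Laplacian on shape-regular simplicial meshes in fixed dimension, where $D$ maps nodal values to the gradient on a simplex.

The condition $p>1$ is needed. For $f(y)=\norm{(y_1-y_0,y_2-y_0)}_2$ and $x=u=(0,1,-1)$, we have $\Delta_f(x;u)=0$, while $\Delta_f(x;tu_+)>0$ for every $t>0$.

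\appendix

\section{Details of the Local Query}\label{app:oracle}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $d\le k-1$ be the arity of $e$ minus one. Write $h=h_e$, $\gamma=\gamma_y$, and $A=A_y$. The strong convexity parameter of $h$ is at least $U^{-O(1)}$, and $L_y\le U^{O(1)}$. By \eqref{eq:gap-bounds}, $A$ contains a ball of radius $U^{-O(1)}$ and lies in the origin-centered ball of radius $U^{O(1)}$.

\paragraph{Rounding the body.}
For $\norm g\le U^{O(1)}$, strong convexity confines the zero-sum maximizer in the definition of $\gamma(g)$ to a ball of radius $U^{O(1)}$. The ellipsoid method therefore computes $\gamma(g)$ within $\varepsilon$, together with a near-maximizer $v$, in $\log^{O(1)}(U/\varepsilon)$ time \cite[Section~4.3]{GLS}.

If the value at $v$ exceeds $1$, then $v$ defines a hyperplane separating $g$ from $A$. If $\gamma(g)\le1+O(\varepsilon)$, then $g$ is within $\varepsilon U^{O(1)}$ of $A$ by \eqref{eq:levels}. This is a weak separation oracle. The shallow-cut ellipsoid method \cite[Section~4.6]{GLS} then finds a center $a$ and an invertible linear map $T:\R^d\to Z_{d+1}$ with
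\[
a+T\mathbb B\subseteq A\subseteq a+C\,T\mathbb B ,
\]
where $\mathbb B$ is the unit ball and $C$ depends only on $k$. By Lemma~\ref{lem:smooth}, $\norm{T^\top u}\asymp N_y(u)\asymp\norm u_y$.

\paragraph{Capacities.}
By Lemma~\ref{lem:width}, the seminorm $\norm{T^\top u}$ satisfies the hypothesis of Lemma~\ref{lem:graph} with constant $O(\kappa)$. Its capacities are $1/\norm{T^{-1}(\ee_i-\ee_j)}$. Multiply them by a suitable known factor $O(\kappa^3)$, and round up to powers of two. This gives $G_e$, with capacities in $[U^{-O(1)},U^{O(1)}]$.

\paragraph{The gradient.}
We have $\nabla\varphi_e(y)=a+T\bar z$, where $\bar z$ is the mean of the density proportional to $\varrho(z)=\exp(-\gamma(a+Tz))$. This function is log-concave, is at most $1$, and is at least $1/e$ on $\mathbb B$. By \eqref{eq:levels}, $\varrho(z)\le\exp(2-\norm z/(2C))$. So restricting $\int\varrho$ and $\int z_i\varrho$ to a centered cube of side $R=O(\log(2/\xi))$ changes them by at most $c\xi$, for any desired constant $c>0$.

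On each axis-parallel line in the cube, $\varrho$ is unimodal and has variation at most $2$. Hence $z_i\varrho$ has variation $O(R)$ there. Replace the integrals by Riemann sums of mesh $\varepsilon$, one coordinate at a time. The total error is $O(\varepsilon R^d)$. Since $\int\varrho=\Omega(1)$, we obtain $\bar z$ within $O(c\xi)$ from $\xi^{-O(1)}$ approximate evaluations of $\gamma$.

For small $c$, the resulting gradient error in any direction $u$ is at most $\xi\norm u_y/2$. Finally, $\norm u_y\ge U^{-O(1)}\norm u$ on $Z_{d+1}$. So we can round the gradient to a zero-sum $O(\log U)$-bit dyadic vector at an additional cost of at most $\xi\norm u_y/2$.
\end{proof}

\end{document}
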